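\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Partial regularity]{Partial regularity for the zero phase special Lagrangian equation in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that continuous viscosity solutions of the special Lagrangian equation with zero phase in dimension four have measure Hessians and are analytic off a closed null set. The proof covers a large class of odd Hessian equations, and gives $W^{2,2}$ estimates for all the uniformly elliptic ones.
\end{abstract}
\maketitle

\section{Introduction}

This paper establishes an interior Hessian estimate and almost everywhere regularity for viscosity solutions of the special Lagrangian equation
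\begin{equation}\label{slag}
\sum_{i=1}^{n}\arctan\lambda_i(D^2u)=\Theta
\end{equation}
with $n=4$ and $\Theta=0$. The gradient graph of a smooth solution is calibrated, hence volume minimizing \cite{HL1}. On a ball, the Dirichlet problem with continuous data has a unique viscosity solution for every $|\Theta|<n\pi/2$ \cite{HL2}. The phase is called subcritical when $|\Theta|<(n-2)\pi/2$, and then the equation is neither convex nor concave. In our case, \eqref{slag} is the middle branch of
\[
\Delta u=\sigma_3(D^2u).
\]
The main result is as follows.

\begin{theorem}\label{T1}
Let $u\in C(\Omega)$ be a viscosity solution of \eqref{slag} with $\Theta=0$ in an open set $\Omega\subset\mathbb R^4$. Then $u\in W^{1,2}_{loc}(\Omega)$, the Hessian $D^2u$ is a Radon measure, and
\begin{equation}\label{est}
\int_{B_R}|D^2u|\le C\Big(R^4+\frac1{R^2}\int_{B_{5R}}|Du|^2\Big)
\qquad\text{whenever }\overline B_{5R}\subset\Omega,
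\end{equation}
with an absolute constant $C$. Moreover, $u$ is real analytic outside a relatively closed set of Lebesgue measure zero.
\end{theorem}

For $|\Theta|\ge(n-2)\pi/2$, viscosity solutions are analytic; see Wang--Yuan \cite{WdY2} and the references there. For subcritical phases, Nadirashvili--Vl\u{a}du\c{t} \cite{NV} and Wang--Yuan \cite{WdY1} found singular $C^{1,\alpha}$ solutions, and Mooney--Savin \cite{MSa} found a solution whose gradient jumps across a surface. This leaves the problem of partial regularity: is a viscosity solution smooth almost everywhere, or indeed anywhere? For semiconvex solutions the answer is yes, by Alexandrov's theorem and Savin's small perturbation theorem \cite{S}. Further results in that class are due to Mooney--Shankar \cite{MSh} and Fan \cite{F}. In dimension three, Li--Wei \cite{LW} proved a Lipschitz estimate for viscosity solutions of small oscillation. To our knowledge, no partial regularity theorem was available for general subcritical viscosity solutions in dimension four.

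A solution in $\mathbb R^3$ with subcritical phase $\Theta$ becomes a zero phase solution in $\mathbb R^4$ when $\frac12x_4^2\tan\Theta$ is subtracted. So the known three dimensional examples show that Theorem \ref{T1} is sharp in two respects. By the example of \cite{MSa}, $u$ need not belong to $W^{2,1}_{loc}$. The entire solutions $\operatorname{Re}\big[e^{2\sqrt{-1}kx_3}(x_1+\sqrt{-1}x_2)^2\big]/2$ of Fan--Li--Wang \cite{FLW} are bounded on $B_5$ uniformly in $k$, and both sides of \eqref{est} are of order $k^2$ for them. Thus the quadratic dependence on the gradient cannot be lowered, and there is no estimate in terms of the oscillation alone.

The proof uses very little about the arctangent. Consider a Hessian equation
\begin{equation}\label{hess}
F(D^2u)=f(\lambda_1,\lambda_2,\lambda_3,\lambda_4)=0,
\end{equation}
where $f$ is continuous, symmetric, strictly increasing in each variable, and \emph{odd}, meaning that $f(-\lambda)=-f(\lambda)$. These properties imply $f(t,t,t,-t)>0$ for $t>0$. We ask for a little more, namely that for some $\delta,T>0$,
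\begin{equation}\label{H}
f(t,t,t,-t-\delta)>0\qquad\text{for all }t\ge T.
\end{equation}
Examples are $\sum\arctan\lambda_i$, $\sum\tanh\lambda_i$, and $\sum\operatorname{sgn}(\lambda_i)|\lambda_i|^\gamma$ with any $\gamma>0$.

\begin{theorem}\label{T2}
Let $f$ be as above, and let $u\in C(\Omega)$ be a viscosity solution of \eqref{hess} in $\Omega\subset\mathbb R^4$. Then $u\in W^{1,2}_{loc}(\Omega)$, $D^2u$ is a Radon measure, \eqref{est} holds with $C=C(f)$, and $u$ is twice differentiable almost everywhere. If $F$ is $C^2$ and $DF$ is positive definite, then $u$ is locally $C^{2,\alpha}$ outside a relatively closed null set.
\end{theorem}

Under uniform ellipticity we get more integrability, however large the ellipticity ratio is.

\begin{theorem}\label{T3}
Let $f$ be symmetric and odd on $\mathbb R^4$, with
\begin{equation}\label{UE}
t\le f(\lambda+te_i)-f(\lambda)\le\Lambda t\qquad\text{for all }\lambda,\ i\text{ and }t\ge0 .
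\end{equation}
Then every viscosity solution of \eqref{hess} belongs to $W^{2,p}_{loc}(\Omega)$ for some $p=p(\Lambda)>2$, and
\begin{equation}\label{est2}
\int_{B_R}|D^2u|^2\le\frac{C(\Lambda)}{R^2}\int_{B_{5R}}|Du|^2
\qquad\text{whenever }\overline B_{5R}\subset\Omega .
\end{equation}
\end{theorem}

For a general nonconvex uniformly elliptic equation, the available Hessian estimate is Lin's $W^{2,\varepsilon}$ estimate \cite{L}, whose exponent degenerates as the ellipticity ratio grows. It is the basis of the partial regularity theorem of Armstrong--Silvestre--Smart \cite{ASS}, and it has no direct counterpart for \eqref{slag}.

The argument runs as follows. On the level set of $F$ one has $\sigma_2(M)\le-c|M|+C$, and $\sigma_2(D^2u)$ is a divergence. For smooth solutions this gives \eqref{est} by integration by parts, a device used by Cordes \cite{C} for linear equations and by Warren--Yuan \cite{WY} for the volume of special Lagrangian graphs. For viscosity solutions there is no approximation by smooth solutions to appeal to. Instead we solve a double obstacle problem for the \emph{Laplacian}. The upper obstacle is an inf-convolution of $u$ and the lower one is a sup-convolution. The resulting function $w$ does not solve \eqref{hess}. But where it touches the upper obstacle, it is both a supersolution of \eqref{hess} and subharmonic, and these two opposite inequalities still force the bound on $\sigma_2$. The lower obstacle is symmetric, and elsewhere $w$ is harmonic. Krylov \cite{K} has used a different regularization of nonconvex equations, which also changes the operator where the Hessian is large.

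An integral bound on the Hessian does not by itself give pointwise second order differentiability in dimension four. For this we prove a local maximum principle, using that the Jacobian of the gradient map is only linear in $|D^2w|$ on the contact set. Savin's theorem then gives regularity, as in \cite{ASS} and in Shankar--Yuan \cite{SY}.

We do not settle the partial regularity problem for nonzero subcritical phases in dimension four, or in dimensions $n\ge5$. There the bound on $\sigma_2$ is false: the level set contains matrices with two large eigenvalues of the same sign and all others bounded.

\textbf{Notation.} Eigenvalues are ordered as $\lambda_1\ge\lambda_2\ge\lambda_3\ge\lambda_4$. We write $|M|^2=\sum\lambda_i^2$, $\sigma_2(M)=\sum_{i<j}\lambda_i\lambda_j$ and $t^+=\max\{t,0\}$. A function is twice differentiable at $x$ if it differs from a quadratic polynomial by $o(|y-x|^2)$ as $y\to x$. In Sections 2 and 3, the positive constants $c$ and $C$ depend at most on $f$.

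\section{Preliminary inequalities}

Since $f$ is symmetric and odd,
\begin{equation}\label{zero}
f(a,b,-b,-a)=0\qquad\text{for all }a,b .
\end{equation}
The following algebraic inequalities come from this identity.

\begin{lemma}\label{alg}
Let $f$ be as in Theorem \ref{T2}, and let $F(M)\le0$. Then
\begin{equation}\label{a1}
\lambda_2+\lambda_4\le0 .
\end{equation}
If also $\tr M\ge-1$, then
\begin{equation}\label{a2}
\sigma_2(M)\le\lambda_1(\lambda_4+\lambda_3^+)+1
\end{equation}
and
\begin{equation}\label{a3}
\sigma_2(M)\le-c|M|+C .
\end{equation}
\end{lemma}

\begin{proof}
Put $P=\lambda_1+\lambda_4$ and $Q=\lambda_2+\lambda_3$. If both were positive, then $f(\lambda)>f(\lambda_1,\lambda_2,-\lambda_2,-\lambda_1)=0$. Hence $\min\{P,Q\}\le0$. Since $\lambda_2+\lambda_4\le\min\{P,Q\}$, this proves \eqref{a1}.

Now let $P+Q\ge-1$, and write
\[
\sigma_2(M)=\lambda_1\lambda_4+\lambda_2\lambda_3+PQ .
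\]
If $Q\le0$, then $\lambda_3^+=0$ and $P\ge|Q|-1$, so that
\[
\lambda_2\lambda_3+PQ\le\tfrac14Q^2+|Q|-Q^2\le1 .
\]
If $Q>0$, then $P\le0$ and $\lambda_2>0$, so that $\lambda_2\lambda_3+PQ\le\lambda_1\lambda_3^+$. This proves \eqref{a2}.

The trace bound gives $\lambda_1\ge-1/4$ and $\lambda_4\ge-1-3\lambda_1$. Therefore
\begin{equation}\label{size}
|M|\le2+6|\lambda_1| ,
\end{equation}
and it suffices to prove \eqref{a3} when $\lambda_1\ge T+\delta+1$. Decreasing $\delta$ preserves \eqref{H}. As $f(1,0,0,0)>0$, we may assume that $f(1,-\delta,-\delta,-\delta)>0$. We claim that
\[
\lambda_4+\lambda_3^+\le-\delta .
\]
If $\lambda_3\le0$, this follows from $f(1,\lambda_4,\lambda_4,\lambda_4)\le f(\lambda)\le0$. If $0<\lambda_3\le T$, then $Q>0$, so $P\le0$ and $\lambda_4+\lambda_3\le T-\lambda_1\le-\delta$. If $\lambda_3>T$, it follows from $f(\lambda_3,\lambda_3,\lambda_3,\lambda_4)\le0$ and \eqref{H}. The claim, \eqref{a2} and \eqref{size} give \eqref{a3}.
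\end{proof}

Inequality \eqref{a1} leads to the following local maximum principle. Its proof is the usual Alexandrov--Bakelman--Pucci argument, except that only an $L^1$ norm of the Hessian is needed.

\begin{proposition}\label{lmp}
Let $v\in W^{2,p}(B_1)$, where $B_1\subset\mathbb R^4$ and $p>4$. Suppose that $\lambda_1(D^2v)+\lambda_3(D^2v)\ge0$ almost everywhere. Then
\[
\sup_{B_{1/2}}v\le C\int_{B_1}\big(|v|+|D^2v|\big).
\]
\end{proposition}

\begin{proof}
We may assume that $(1-|x|)^4v(x)$ has a positive maximum, at a point $x_0\in B_1$. Set
\[
h=v(x_0),\qquad d=\frac{1-|x_0|}2,\qquad K=\frac{64h}{d^2}.
\]
Then $v\le16h$ in $\overline B_d(x_0)$. For $|\xi|\le h/(2d)$, the function
\[
v(x)-\frac K2|x-x_0|^2+\xi\cdot(x-x_0)
\]
equals $h$ at $x_0$ and is negative on $\partial B_d(x_0)$. So its maximum over $\overline B_d(x_0)$ is attained only at interior points, and at each of them
\[
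v(x)\ge\frac h2,\qquad K(x-x_0)-Dv(x)=\xi .
\]
Let $E$ be the compact set of all these maximum points, as $\xi$ varies. Almost everywhere on $E$ we have $\lambda_1\le K$, and hence $\lambda_3\ge-K$. Consequently
\[
0\le\det(KI-D^2v)\le(2K)^3\big(K+|D^2v|\big)\qquad\text{a.e. on }E .
\]
The area formula holds for $W^{1,p}$ maps with $p>4$ \cite{MM}. Applied to $K(x-x_0)-Dv$, it yields
\[
c\Big(\frac hd\Big)^4\le K^3\Big(K|E|+\int_{B_1}|D^2v|\Big).
\]
Since $K|E|\le128d^{-2}\int_{B_1}|v|$, we obtain $hd^4\le C\int_{B_1}(|v|+|D^2v|)$. Finally, $\sup_{B_{1/2}}v\le2^4(2d)^4h$ by the choice of $x_0$.
\end{proof}

\section{Proof of Theorems 1.1 and 1.2}

We prove Theorem \ref{T2} and deduce Theorem \ref{T1} at the end. The equation is invariant under translations and under $u\mapsto u(Rx)/R^2$. So we may take $R=1$ and assume $\overline B_5\subset\Omega$.

\textbf{The approximation.} Let $\tau\in(0,1/2]$ be a constant to be fixed below. Let $\varphi$ be a positive multiple of $\big((|x|^2-1)^+\big)^3$ with $|D^2\varphi|\le\tau$ in $B_4$. Thus $\varphi$ is $C^2$, vanishes in $B_1$, and is positive outside $\overline B_1$. Define
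\[
u^\varepsilon(x)=\max_{y\in\overline B_5}\Big[u(y)-\frac{|x-y|^2}{2\varepsilon}\Big],\qquad
u_\varepsilon(x)=\min_{y\in\overline B_5}\Big[u(y)+\frac{|x-y|^2}{2\varepsilon}\Big].
\]
We recall the standard properties of these convolutions \cite[Section 5.1]{CC}. On $\overline B_4$ they satisfy $u_\varepsilon\le u\le u^\varepsilon$ and converge uniformly to $u$. In the sense of distributions, $D^2u^\varepsilon\ge-I/\varepsilon$ and $D^2u_\varepsilon\le I/\varepsilon$. Both are twice differentiable almost everywhere, and for small $\varepsilon$,
\[
F(D^2u^\varepsilon)\ge0\ge F(D^2u_\varepsilon)\qquad\text{a.e. in }B_4 .
\]
Put $\eta=\varepsilon+\max_{\overline B_4}(u^\varepsilon-u_\varepsilon)$, which tends to zero with $\varepsilon$. The obstacles are
\[
\psi^+=u_\varepsilon+\eta+\varphi,\qquad\psi^-=u^\varepsilon-\eta-\varphi .
\]
They satisfy
\begin{equation}\label{gap}
u-\varphi-\eta\le\psi^-<u-\varphi\le u+\varphi<\psi^+\le u+\varphi+\eta\qquad\text{on }\overline B_4 .
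\end{equation}

\begin{proposition}\label{approx}
For small $\varepsilon$ there is a function $w=w^{(\varepsilon)}$, belonging to $W^{2,p}_{loc}(B_4)$ for all $p<\infty$, with $\psi^-\le w\le\psi^+$, such that at almost every point of $B_4$ one of the following holds:
\begin{enumerate}
\item[(a)] $w=\psi^+$, \ $\Delta w\ge0$, \ and $F(D^2w-D^2\varphi)\le0$;
\item[(b)] $w=\psi^-$, \ $\Delta w\le0$, \ and $F(D^2w+D^2\varphi)\ge0$;
\item[(c)] $\Delta w=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the bounded penalization of Lewy and Stampacchia \cite{LS}. With $K=4/\varepsilon+1$, we have $\Delta\psi^+\le K$ and $\Delta\psi^-\ge-K$ as distributions. For $s>0$ let $\gamma_s(t)=\min\{t^+/s,1\}$. By the Schauder fixed point theorem, there is $w_s\in C(\overline B_4)\cap W^{2,p}_{loc}(B_4)$ with
\[
\Delta w_s=K\gamma_s(w_s-\psi^+)-K\gamma_s(\psi^--w_s)\ \text{ in }B_4,\qquad w_s=u\ \text{ on }\partial B_4 .
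\]
The open set $\{w_s-\psi^+>s\}$ is compactly contained in $B_4$. In this set $\Delta w_s=K$, so $w_s-\psi^+$ is subharmonic there, with boundary value $s$. Hence the set is empty. Likewise $w_s\ge\psi^--s$.

Since $|\Delta w_s|\le K$, along a sequence $s\to0$ the functions $w_s$ converge, locally uniformly and weakly in each $W^{2,p}_{loc}$, to some $w$ with $\psi^-\le w\le\psi^+$. On a compact subset of the open set $\{w>\psi^-\}$, the second penalty term vanishes for small $s$. Therefore $\Delta w\ge0$ almost everywhere in $\{w>\psi^-\}$. In the same way, $\Delta w\le0$ almost everywhere in $\{w<\psi^+\}$. As $\psi^-<\psi^+$, this gives (c) between the obstacles and the signs of $\Delta w$ in (a) and (b).

Almost every point of $\{w=\psi^+\}$ is a point where $w$ and $\psi^+$ are twice differentiable and $\psi^+-w$ has a minimum. There $D^2w-D^2\varphi\le D^2u_\varepsilon$, so $F(D^2w-D^2\varphi)\le0$. The argument on $\{w=\psi^-\}$ is the same.
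\end{proof}

Because $\varphi=0$ in $B_1$, \eqref{gap} shows that $w^{(\varepsilon)}\to u$ uniformly in $B_1$.

\textbf{The Hessian measure estimate.} For symmetric $4\times4$ matrices with $|N|\le\tau$,
\begin{equation}\label{pert}
\begin{aligned}
\sigma_2(M+N)&=\sigma_2(M)+\tr M\tr N-\tr(MN)+\sigma_2(N)\\
&\le\sigma_2(M)+5\tau|M|+1 .
\end{aligned}
\end{equation}
Fix $\tau=\min\{1/2,c/10\}$, with $c$ from \eqref{a3}. In case (a), the matrix $M=D^2w-D^2\varphi$ has $F(M)\le0$ and $\tr M\ge-2\tau\ge-1$. In case (b), the same is true of $M=-D^2w-D^2\varphi$, because $F$ is odd. In case (c), $\sigma_2(D^2w)=-|D^2w|^2/2$. Since $\sigma_2$ is even, \eqref{a3} and \eqref{pert} give in all three cases
\begin{equation}\label{point}
\sigma_2(D^2w)\le-c|D^2w|+C\qquad\text{a.e. in }B_4 .
\end{equation}

Take $\chi\in C_c^\infty(B_3)$ with $\chi\ge0$, and $\chi=1$ in $B_2$. The identity
\[
2\int\chi\,\sigma_2(D^2w)=\int\Big(D^2\chi(Dw,Dw)-\Delta\chi\,|Dw|^2\Big)
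\]
holds for smooth $w$ by integration by parts, and hence for $w\in W^{2,2}_{loc}$. It implies
\begin{equation}\label{null}
-\int\chi\,\sigma_2(D^2w)\le C\int_{B_3\setminus B_2}|Dw|^2 .
\end{equation}

We have no gradient bound for $u$ yet, and this is the reason for opening the obstacles by $\varphi$. On the annulus $A=B_{7/2}\setminus\overline B_{3/2}$ we have $\varphi\ge c_1>0$. Let $g$ be a mollification of $u$, at a radius less than $1$, with $|g-u|\le c_1$ in $B_4$. Note that $g$ does not depend on $\varepsilon$. By \eqref{gap}, in $A$ we have $\psi^-<g<\psi^+$, and $|w-g|\le C$ once $\eta\le1$. Proposition \ref{approx} now gives
\[
(w-g)\Delta w\ge0\qquad\text{a.e. in }A .
\]
Multiply by $\zeta^2$, where $\zeta\in C_c^\infty(A)$ equals $1$ on $B_3\setminus B_2$, and integrate by parts:
\[
\int\zeta^2|Dw|^2\le\int\zeta^2Dw\cdot Dg-2\int\zeta(w-g)D\zeta\cdot Dw .
\]
By the Cauchy inequality,
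\begin{equation}\label{cacc}
\int_{B_3\setminus B_2}|Dw|^2\le C\Big(1+\int_{B_4}|Dg|^2\Big).
\end{equation}
Combining \eqref{point}, \eqref{null} and \eqref{cacc}, we find that for all small $\varepsilon$,
\begin{equation}\label{uniform}
\int_{B_1}|D^2w^{(\varepsilon)}|\le C\Big(1+\int_{B_4}|Dg|^2\Big).
\end{equation}

It follows that $D^2u$ is a measure in $B_1$, with mass at most the right side of \eqref{uniform}. Next, for $\zeta\in C_c^\infty(B_1)$,
\[
\int\zeta^2|Dw|^2=-\int\zeta^2w\Delta w+\frac12\int w^2\Delta(\zeta^2),
\]
and the right side is bounded independently of $\varepsilon$. So $u\in W^{1,2}_{loc}(B_1)$. This applies near every point of $\Omega$, so $u\in W^{1,2}_{loc}(\Omega)$ and $D^2u$ is a Radon measure in $\Omega$. Then $\int_{B_4}|Dg|^2\le\int_{B_5}|Du|^2$, and \eqref{est} follows.

\textbf{Twice differentiability.} We claim that the eigenvalues of $D^2w$ satisfy
\begin{equation}\label{saddle}
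\lambda_1+\lambda_3\ge0\ge\lambda_2+\lambda_4\qquad\text{a.e. in }B_1 .
\end{equation}
We always have $\lambda_1+\lambda_3\ge\Delta w/2\ge\lambda_2+\lambda_4$, which settles case (c). In case (a) it gives the first inequality, and the second is \eqref{a1}, because $\varphi=0$ in $B_1$. Case (b) is symmetric.

By \eqref{saddle}, Proposition \ref{lmp} applies to $\pm(w-\ell)$ for every affine function $\ell$, on every ball with $\overline B_r(x)\subset B_1$. After scaling and using the Poincar\'e inequality, we get
\[
\inf_{\ell}\sup_{B_{r/2}(x)}|w-\ell|\le\frac C{r^2}\int_{B_r(x)}|D^2w| .
\]
By \eqref{uniform}, along a sequence $\varepsilon\to0$ the measures $|D^2w^{(\varepsilon)}|\,dx$ converge weakly to a finite measure $\mu$ on $B_1$. Hence
\[
\inf_{\ell}\sup_{B_{r/2}(x)}|u-\ell|\le\frac C{r^2}\,\mu\big(\overline B_r(x)\big).
\]
For almost every $x$ we have $\mu(\overline B_r(x))=O(r^4)$ as $r\to0$. At such a point there are affine functions $\ell_r$ with $|u-\ell_r|=O(r^2)$ in $B_{r/2}(x)$. Then $|D\ell_r-D\ell_{r/2}|=O(r)$. Summing over dyadic radii, and using that $u$ is bounded, we obtain an affine function $\ell_x$ and an integer $j$ with
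\begin{equation}\label{touch}
|u(y)-\ell_x(y)|\le j|y-x|^2\qquad\text{for all }y\in B_1 .
\end{equation}

The passage from \eqref{touch} to twice differentiability is classical, and we include the argument. Let $E_j$ be the set of $x\in B_1$ for which \eqref{touch} holds with some $\ell_x$. It is relatively closed. If it is nonempty, put
\[
\underline u(y)=\sup_{x\in E_j}\big[\ell_x(y)-j|y-x|^2\big],\qquad
\overline u(y)=\inf_{x\in E_j}\big[\ell_x(y)+j|y-x|^2\big].
\]
Then $\underline u$ is semiconvex, $\overline u$ is semiconcave, and $\underline u\le u\le\overline u$ with equality on $E_j$. By Alexandrov's theorem, almost every point of $E_j$ is a density point of $E_j$ at which $\underline u$ and $\overline u$ are twice differentiable. Their Taylor polynomials must agree at such a point, so $u$ is twice differentiable there. The sets $E_j$ cover almost all of $B_1$. Therefore $u$ is twice differentiable almost everywhere in $\Omega$.

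\textbf{Regularity.} We use Savin's theorem \cite{S} in the following form. Let $G$ be a nondecreasing function on symmetric matrices that vanishes at $0$, and is $C^2$ and uniformly elliptic near $0$. Then there is $c_0>0$ such that every viscosity solution of $G(D^2v)=0$ with $|v|\le c_0$ in $B_1$ belongs to $C^{2,\alpha}(B_{1/2})$.

Assume that $F$ is $C^2$ with $DF$ positive definite. Let $u$ be twice differentiable at $x$, with Taylor polynomial $q$. The viscosity inequalities give $F(D^2q)=0$. The functions
\[
v_r(y)=r^{-2}(u-q)(x+ry)
\]
solve $G(D^2v_r)=0$ with $G(M)=F(M+D^2q)$, and tend to zero uniformly in $B_1$ as $r\to0$. So $u$ is $C^{2,\alpha}$ near $x$. The set of points near which $u$ is $C^{2,\alpha}$ is thus open and of full measure. This proves Theorem \ref{T2}.

The function $f=\sum\arctan\lambda_i$ satisfies \eqref{H} with $\delta=T=1$, since $3\arctan t\ge3\pi/4>\pi/2$ for $t\ge1$. The operator $F$ is real analytic, with $DF(M)=(I+M^2)^{-1}$. Classical solutions are therefore analytic, and Theorem \ref{T1} follows. \qed

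\section{Proof of Theorem 1.3}

In this section the constants depend only on $\Lambda$. By \eqref{zero} and \eqref{UE}, $f(t,t,t,-t-1)\ge2t-\Lambda$ for $t\ge0$. So \eqref{H} holds and Theorem \ref{T2} applies. Uniform ellipticity improves \eqref{a3} as follows.

\begin{lemma}\label{alg2}
Under \eqref{UE}, if $F(M)\le0$ and $\tr M\ge-1$, then
\[
\sigma_2(M)\le-c|M|^2+C .
\]
\end{lemma}

\begin{proof}
By \eqref{a2} and \eqref{size}, it suffices to show that
\[
\lambda_4+\lambda_3^+\le-\frac{\lambda_1}{3\Lambda}\qquad\text{when }\lambda_1\ge0 .
\]
If $\lambda_3\le0$, this follows from
\[
0\ge f(\lambda_1,\lambda_4,\lambda_4,\lambda_4)\ge\lambda_1-3\Lambda|\lambda_4| .
\]
If $\lambda_3>0$, then $Q=\lambda_2+\lambda_3>0$, and so $P=\lambda_1+\lambda_4\le0$. Comparing $\lambda$ with $(\lambda_1,\lambda_2,-\lambda_2,-\lambda_1)$ gives $0\ge f(\lambda)\ge Q-\Lambda|P|$. Hence $|P|\ge\lambda_3/\Lambda$, and
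\[
\lambda_4+\lambda_3=-\lambda_1-|P|+\lambda_3\le-\lambda_1+\Big(1-\frac1\Lambda\Big)\lambda_3\le-\frac{\lambda_1}\Lambda .
\qedhere
\]
\end{proof}

Again let $R=1$, and take the functions $w$ of Proposition \ref{approx} with $\tau=1/2$. Lemma \ref{alg2} and \eqref{pert} replace \eqref{point} by
\[
\sigma_2(D^2w)\le-c|D^2w|^2+C\qquad\text{a.e. in }B_4 .
\]
We combine this with \eqref{null} and \eqref{cacc}, and let $\varepsilon\to0$. The result is that $u\in W^{2,2}(B_1)$, with
\[
\int_{B_1}|D^2u|^2\le C\Big(1+\int_{B_5}|Du|^2\Big).
\]
For $t>0$, the function $tu$ solves the equation given by $tf(\lambda/t)$, which is symmetric and odd and satisfies \eqref{UE} with the same $\Lambda$. Applying the last estimate to $tu$ and letting $t\to\infty$ removes the additive constant. Scaling then gives \eqref{est2}.

Finally, apply \eqref{est2} to $u$ minus a suitable affine function. The Sobolev--Poincar\'e inequality in $\mathbb R^4$ yields
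\[
\Big(\frac1{R^4}\int_{B_R}|D^2u|^2\Big)^{1/2}\le C\Big(\frac1{R^4}\int_{B_{5R}}|D^2u|^{4/3}\Big)^{3/4}.
\]
By Gehring's lemma in its local form \cite[Chapter V]{G}, $D^2u\in L^p_{loc}(\Omega)$ for some $p(\Lambda)>2$. This completes the proof of Theorem \ref{T3}. \qed

\begin{thebibliography}{WdY2}

\bibitem[ASS]{ASS} S. Armstrong, L. Silvestre and C. Smart, \emph{Partial regularity of solutions of fully nonlinear, uniformly elliptic equations}, Comm. Pure Appl. Math. 65 (2012), 1169--1184.

\bibitem[CC]{CC} L. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc. Colloq. Publ. 43, 1995.

\bibitem[C]{C} H. O. Cordes, \emph{Zero order a priori estimates for solutions of elliptic differential equations}, Proc. Sympos. Pure Math. 4 (1961), 157--166.

\bibitem[F]{F} Z. Fan, \emph{Geometric regularity for semi-convex viscosity solutions to the special Lagrangian equation}, arXiv:2609.07458.

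\bibitem[FLW]{FLW} Z. Fan, C. Li and Z. Wang, \emph{Failure of interior H\"older and gradient estimates for the subcritical special Lagrangian equation}, arXiv:2609.01531.

\bibitem[G]{G} M. Giaquinta, \emph{Multiple integrals in the calculus of variations and nonlinear elliptic systems}, Ann. of Math. Stud. 105, 1983.

\bibitem[HL1]{HL1} R. Harvey and H. B. Lawson, \emph{Calibrated geometries}, Acta Math. 148 (1982), 47--157.

\bibitem[HL2]{HL2} R. Harvey and H. B. Lawson, \emph{Dirichlet duality and the nonlinear Dirichlet problem}, Comm. Pure Appl. Math. 62 (2009), 396--443.

\bibitem[K]{K} N. V. Krylov, \emph{On the existence of smooth solutions for fully nonlinear elliptic equations with measurable ``coefficients'' without convexity assumptions}, arXiv:1203.1298.

\bibitem[LS]{LS} H. Lewy and G. Stampacchia, \emph{On the regularity of the solution of a variational inequality}, Comm. Pure Appl. Math. 22 (1969), 153--188.

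\bibitem[LW]{LW} C. Li and W. Wei, \emph{Sharp small-height estimates for subcritical special Lagrangian equations in dimension three}, arXiv:2610.01986.

\bibitem[L]{L} F.-H. Lin, \emph{Second derivative $L^p$-estimates for elliptic equations of nondivergent type}, Proc. Amer. Math. Soc. 96 (1986), 447--451.

\bibitem[MM]{MM} M. Marcus and V. J. Mizel, \emph{Transformations by functions in Sobolev spaces and lower semicontinuity for parametric variational problems}, Bull. Amer. Math. Soc. 79 (1973), 790--795.

\bibitem[MSa]{MSa} C. Mooney and O. Savin, \emph{Non $C^1$ solutions to the special Lagrangian equation}, Duke Math. J. 173 (2024); arXiv:2303.14282.

\bibitem[MSh]{MSh} C. Mooney and R. Shankar, \emph{Semi-convex viscosity solutions of the special Lagrangian equation}, arXiv:2510.17202.

\bibitem[NV]{NV} N. Nadirashvili and S. Vl\u{a}du\c{t}, \emph{Singular solution to special Lagrangian equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010), 1179--1188.

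\bibitem[S]{S} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007), 557--578.

\bibitem[SY]{SY} R. Shankar and Y. Yuan, \emph{Hessian estimates for the sigma-2 equation in dimension four}, Ann. of Math. 201 (2025); arXiv:2305.12587.

\bibitem[WdY1]{WdY1} D. Wang and Y. Yuan, \emph{Singular solutions to special Lagrangian equations with subcritical phases and minimal surface systems}, Amer. J. Math. 135 (2013), 1157--1177.

\bibitem[WdY2]{WdY2} D. Wang and Y. Yuan, \emph{Hessian estimates for special Lagrangian equations with critical and supercritical phases in general dimensions}, Amer. J. Math. 136 (2014), 481--499.

\bibitem[WY]{WY} M. Warren and Y. Yuan, \emph{Explicit gradient estimates for minimal Lagrangian surfaces of dimension two}, Math. Z. 262 (2009), 867--879.

\end{thebibliography}
\end{document}
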